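\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{thmtools, thm-restate}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\declaretheorem[name=Theorem]{thm}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\problem}[1]{\textsf{#1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ex}{ex}

\title{Multigraphs Can Be Optimally Edge Colored in Time $2^{O(n^{1.81})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamic programming computes the chromatic index of an $n$-vertex simple graph in time $2^{O(n^2)}$, and integer programming handles multigraphs in time $2^{O(n^2\log n)}$. Is a quadratic exponent necessary? We show that it is not, however large the edge multiplicities are: a deterministic algorithm finds an optimal edge coloring of any multigraph in time $2^{O(n^{9/5}\log^2 n)}$ times a polynomial in the input length. The method also finds a heaviest $k$-edge-colorable subgraph and a cheapest packing of $k$ perfect matchings. The main step shows that only few ways of dividing the edges between two halves of the palette need to be tried.
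\end{abstract}

\section{Overview of New Results}

Most classical NP-hard problems on $n$-vertex graphs can be solved in time $2^{O(n\log n)}$. \problem{Edge Coloring} has long been a prominent exception. It asks for a partition of the edges into as few matchings as possible, and this minimum is the chromatic index $\chi'$. Kowalik and Soca{\l}a~\cite{KS} survey the question of whether time $2^{o(n^2)}$ suffices for simple graphs.

Kulikov and Mihajlin~\cite{KM} proved that a fine-grained reduction giving a lower bound $\alpha^{n^2}$ from \problem{SAT}, \problem{$3$-SUM}, or \problem{APSP} would refute the hypothesis it starts from. Their proof tabulates all small instances. It yields no algorithm for \problem{Edge Coloring}, and it leaves room for lower bounds such as $2^{n^2/\log n}$. It also needs instances to have $O(n^2)$ bits, which fails for multigraphs.

We give an algorithm, and it works for all multigraphs. Below, multiplicities are written in binary, $s$ is the bit-length of the input, and a coloring is reported as a list of matchings with repetition counts.

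\begin{restatable}{thm}{mainthm}\label{thm:main}
A deterministic algorithm finds the chromatic index and an optimal edge coloring of an $n$-vertex multigraph in time
\[2^{O(n^{9/5}\log^2 n)}\cdot\poly(s)\,.\]
If the multiplicities are at most $n^{O(1)}$, polynomial space suffices.
\end{restatable}

The result extends to the setting where the multigraph itself has to be chosen, subject to bounds on its multiplicities.

\begin{restatable}{thm}{optthm}\label{thm:opt}
Suppose that we are given an integer $k\ge1$ and, for each pair $e$ of vertices, an integer weight $c_e$ and integer bounds $0\le l_e\le h_e\le k$. Among the $k$-edge-colorable multigraphs with multiplicities $l_e\le x_e\le h_e$, one that maximizes $\sum_e c_ex_e$ (if any exists) can be found deterministically in time
\[2^{O(n^{9/5}\log^2 n)}\cdot k^{O(n^{5/3})}\cdot\poly(s)\,.\]
\end{restatable}

For $k\le n^{O(1)}$ this solves several problems in time $2^{O(n^{1.81})}\poly(s)$. Taking $l=0$ gives \problem{Maximum Weight $k$-Edge-Colorable Subgraph}. Weights $C-\operatorname{cost}(e)$ with a large $C$ give the cheapest $k$ disjoint perfect matchings. Unit weights, with $l_e=1$ and $h_e=k$ on the edges of a graph, decide whether it can be covered by $k$ perfect matchings.

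\subsection{Known Algorithms and Hardness Results}

For simple graphs, $\chi'$ equals the maximum degree $\Delta$ or $\Delta+1$ by Vizing's theorem, and telling which is NP-hard~\cite{Holyer}. For multigraphs, the Goldberg--Seymour theorem~\cite{CJZ} likewise leaves two candidate values. With $m$ edges, the exact value can be found in time $2^m\poly(m)$~\cite{BHK}. Akmal and Koana~\cite{AK} improved this to randomized time $2^{m-3n/5}\poly(n)$ for simple graphs. For large multiplicities, one writes an integer program with a variable for each matching and $\binom n2$ equations. It can be solved in time $2^{O(n^2\log n)}\poly(s)$~\cite{EW,JR}. Every published bound that we know has exponent at least $n^{2-o(1)}$ in the worst case.

The recent refutations of ETH~\cite{OpenAI,Anthropic} save a polylogarithmic factor in the exponent for \problem{$3$-SAT}. They leave intact the Satisfiability Hypothesis (SH), by which formulas of size $\ell$ require time $2^{\ell^{1-o(1)}}$; see~\cite{MIT}. The reduction of~\cite{KS} turns such a formula into an instance of \problem{List Edge Coloring} on a simple graph with $O(\sqrt\ell)$ vertices. So under SH the list problem has no $2^{O(n^{2-\varepsilon})}$ algorithm, and Theorem~\ref{thm:main} separates the two problems. The theorem also gives a barrier in the spirit of~\cite{KM}: if \problem{$3$-SAT} reduces in polynomial time to coloring a multigraph with $O(\ell^{b})$ vertices, for some $b<5/9$, then SH is false.

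\subsection{Origins and Limits of the Method}

Several ingredients are old. Recoloring the union of two color classes is the Kempe chain method. Gabow~\cite{Gabow} colored bipartite multigraphs by repeatedly halving the palette. Our treatment of large multiplicities builds on the way Jansen and Rohwedder~\cite{JR} halve the right-hand side of an integer program. Counting graphs that avoid a bipartite pattern by means of the Sauer--Shelah lemma is familiar from work on hereditary classes~\cite{ABBM}. The main new ingredient is an exact exchange of edges between two arbitrary colorings (Lemma~\ref{lem:trade}).

We do not reach time $2^{O(n)}$. Under SH, Holyer's reduction gives a lower bound of $2^{n^{1-o(1)}}$, so the right power of $n$ for multigraphs remains open between $1$ and $9/5$. Our hidden constants come from Ramsey's theorem and are enormous.

\section{General Setting}

\subsection{Multigraphs as Vectors}

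The vertex set is $[n]=\{1,\dots,n\}$ with $n\ge2$, and there are no loops. Let $P$ be the set of all $d=\binom n2$ pairs of vertices. A multigraph is a vector $x\in\mathbb Z_{\ge0}^P$, and $e$ is an \emph{edge} of $x$ if $x_e\ge1$. Inequalities, floors, minima, and maxima of vectors are coordinatewise. For $F\subseteq P$, the vector $x|_F$ agrees with $x$ on $F$ and is zero elsewhere.

We call $x$ \emph{$k$-colorable} if it is a sum of $k$ matchings, possibly empty. These matchings are the \emph{classes} of the coloring. The words ``red'' and ``blue'' below are auxiliary labels and never name classes. Logarithms are binary.

\subsection{Standard Combinatorial Tools}

\begin{description}
\item[K\H{o}v\'ari--S\'os--Tur\'an~\cite{KST}:] for fixed $a\le b$, the largest number $\ex(n,K_{a,b})$ of edges in a simple $n$-vertex graph with no $K_{a,b}$ is $O(n^{2-1/a})$.
\item[Sauer--Shelah~\cite{Sauer,Shelah}:] a family of subsets of a $d$-element set that shatters no set of size $D+1$ has at most $(d+1)^D$ members. (A set is shattered if each of its subsets is its intersection with some member.)
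\item[Product Ramsey theorem~\cite{GRS}:] for all $r,\kappa,L$ there is $t$ such that every function with at most $\kappa$ values on a product of $r$ sets of size $t$ is constant on a product of $r$ subsets of size $L$.
\item[Eisenbrand--Shmonin~\cite{ES}:] a nonnegative integer combination of vectors from $X\subseteq\{0,1\}^r$ can be rewritten as such a combination of at most $2r\log(4r)$ vectors from $X$.
\end{description}

\subsection{Reduced Vectors}

For multigraphs $l\le h$, the \emph{box} $[l,h]$ consists of all integer vectors between them. Its \emph{width} is $\max_e(h_e-l_e)$, and a pair $e$ is \emph{free} if $l_e<h_e$.

\begin{definition}
Let $a\le b$ be constants. A \emph{rule of shape $(a,b)$} is a polynomial-time procedure that takes disjoint vertex sets $A,B$ of sizes $a,b$ and labels each of the $ab$ pairs between them red or blue. A vector $y\in[l,h]$ is \emph{reduced} if there is no $(A,B)$ such that $y_e>l_e$ for all its red pairs and $y_e<h_e$ for all its blue pairs. The \emph{code} of $y$ assigns to each free pair $e$ the symbol $\top$ if $y_e=h_e$, and the number $y_e-l_e$ otherwise.
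\end{definition}

If $y$ is reduced in $[l,h]$, then $y|_F$ is reduced in $[l|_F,h|_F]$ for every $F$. Indeed, a witness $(A,B)$ to the contrary uses only free pairs, so it would also be a witness for $y$.

\begin{lemma}\label{lem:count}
Fix a rule of shape $(a,b)$ and an integer $W\ge1$. Put $D=\ex(n,K_{a,b})$ and $N(W)=(n^2W)^{2D}$. For each $F\subseteq P$, the reduced vectors of all boxes of width at most $W$ whose set of free pairs is $F$ have at most $N(W)$ codes altogether.

In particular, a box of width at most $W$ has at most $N(W)$ reduced vectors. They can be listed in polynomial space and in time $W\cdot N(W)$ times a polynomial.
\end{lemma}

\begin{proof}
For a reduced $y$, let $Y=\{e: y_e>l_e\}$ and $Z=\{e: l_e<y_e<h_e\}$. Both are subsets of $F$. The code is determined by $Y$, $Z$, and the values of $y-l$ on $Z$.

A copy of $K_{a,b}$ inside $Z$ would show that $y$ is not reduced. Hence $|Z|\le D$, and there are at most $(dW+1)^D$ choices for $Z$ with its values.

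Now suppose that all pairs between $A$ and $B$ lie in $F$. Then $Y$ cannot cut out exactly the red ones, since the blue ones would then satisfy $y_e=l_e<h_e$. So the family of all possible sets $Y$ shatters no copy of $K_{a,b}$, and therefore no set of $D+1$ pairs. It has at most $(d+1)^D$ members. The product of the two bounds is at most $N(W)$.

To list the reduced vectors, fix the coordinates one by one. Backtrack whenever the current prefix is not reduced in the correspondingly restricted box, which is tested by trying all $(A,B)$. At most $N(W)$ prefixes of each length survive, and each has at most $W+1$ extensions.
\end{proof}

\section{Exchanging Edges Between Two Colorings}\label{sec:exchange}

Divide the classes of a coloring into two groups, with sums $y$ and $z$. We want to modify the coloring so that $y$ becomes reduced. Progress is measured by the potential
\[\Phi(y)=\sum_{\{u,v\}\in P}u\cdot v\cdot y_{\{u,v\}}\,.\]

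The plan is as follows. Any three disjoint edges of a colorable multigraph can be rewired without harming colorability, but we cannot choose the rewiring, and it changes the multigraph. We therefore look for many rewirings that cancel exactly: each edge created by one of them is destroyed by another. Inside a large $K_{5,T}$, Ramsey's theorem makes the rewirings predictable, so that they define a process with finitely many states. We show that this process never gets stuck. It must then run into a cycle, and the cycle provides the cancellation.

\subsection{Rewiring Three Edges}

\begin{lemma}\label{lem:three}
Let $u_1v_1,u_2v_2,u_3v_3$ be edges of a $k$-colorable multigraph, on six distinct vertices. There is a permutation $\pi\ne\mathrm{id}$ of $\{1,2,3\}$ such that replacing one copy of each $u_rv_r$ by $u_rv_{\pi(r)}$ gives a $k$-colorable multigraph.
\end{lemma}

\begin{proof}
To \emph{switch} two disjoint edges is to replace them by one of the two other perfect matchings on their four ends. We claim that one of the two switches preserves $k$-colorability. If the edges are in the same class, either switch does. Otherwise, the sum of their two classes is bipartite with maximum degree at most two. One switch respects this bipartition. It preserves degrees, so its result consists of paths and even cycles and is again a sum of two matchings.

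Switch $u_1v_1$ with $u_2v_2$, preserving colorability. If this gives $u_1v_2$ and $u_2v_1$, we are done. Otherwise it gives $u_1u_2$ and $v_1v_2$. Next switch $u_1u_2$ with $u_3v_3$. This gives $u_iu_3$ and $u_jv_3$, where $\{i,j\}=\{1,2\}$. Finally switch $u_iu_3$ with $v_1v_2$. Both outcomes match $\{u_i,u_3\}$ to $\{v_1,v_2\}$, so we obtain a permutation with $\pi(j)=3$.
\end{proof}

\subsection{A Finite Process}

This subsection concerns one fixed finite object. There are five \emph{hubs} $1,\dots,5$ and a thousand \emph{slots} $1,\dots,1000$. The slots are cut into $100$ \emph{blocks} of ten consecutive slots. Each slot $i$ has a \emph{type} $\tau(i)$, which is a set of two hubs, and each of the ten types occurs once in every block.

An \emph{assignment} is a map $f$ from slots to hubs that sends exactly $200$ slots to each hub. Under $f$, slot $i$ is \emph{red} if $f(i)\in\tau(i)$ and \emph{blue} otherwise. We use two kinds of triples.
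\begin{itemize}
\item A \emph{red triple} consists of red slots $i_1<i_2<i_3$ with $f(i_1)<f(i_2)<f(i_3)$.
\item A \emph{blue triple} consists of blue slots $i_1,i_2,i_3$ with $\tau(i_1)=\{f(i_2),f(i_3)\}$ and $f(i_3)\in\tau(i_2)$.
\end{itemize}
In both cases the three hubs are distinct. Every nontrivial permutation of the hubs of a blue triple makes one of its slots red. Indeed, if $i_1$ moves then it becomes red, and otherwise $i_2$ moves to $f(i_3)$ and becomes red.

\begin{lemma}\label{lem:triple}
Every assignment has a red triple or a blue triple.
\end{lemma}

\begin{proof}
Suppose that $f$ has neither. Split the red slots into two subsequences: those preceded by no red slot with a smaller hub, and the rest. Along the first, $f$ never increases by definition. Along the second, $f$ never increases because there is no red triple. Each subsequence thus changes its hub at most four times.

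Call a block \emph{regular} if neither subsequence changes its hub between two slots of the block. At most $8$ blocks, with $80$ slots in total, are not regular. For each regular block, fix a set $S$ of two hubs that receives all its red slots. Since $100(2|U|-1)+80<200|U|$, we have the following.
\begin{itemize}
\item[(a)] For each nonempty set $U$ of hubs, some regular block sends at least $2|U|$ slots to $U$.
\end{itemize}

Let $Q$ be the set of hubs that receive a blue slot. Define a graph $\Gamma$ on $Q$ by joining $p$ and $q$ if all slots of type $\{p,q\}$ are red. It has three properties.
\begin{itemize}
\item[(b)] The set $S$ of each regular block meets every edge of $\Gamma$.
\item[(c)] If $i$ is blue and $q\in\tau(i)\cap Q$, then $q$ is adjacent to $f(i)$.
\item[(d)] Any two nonadjacent vertices of $\Gamma$ have a common neighbor.
\end{itemize}
Property (b) is immediate. If (c) failed, there would be a blue slot $i_1$ of type $\{f(i),q\}$. With a blue slot $i_3$ sent to $q$, we would get the blue triple $i_1,i,i_3$. For (d), take a blue slot whose type consists of the two vertices, and apply (c) twice.

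\emph{First, $|Q|\ge3$.} Otherwise $Q$ is contained in some type. Slots of this type cannot be blue, so every $S$ meets this type. The three hubs outside it receive only red slots, and at most one of them lies in $S$. As a hub belongs to four types, these three hubs receive at most four slots from each regular block. This contradicts (a).

\emph{Second, $\Gamma$ is a star.} It is connected by (d), so it suffices to find a hub $p$ that meets all its edges. If some hub $u$ lies outside $Q$, then by (a) it belongs to some $S$. By (b), the other element of this $S$ can serve as $p$.

Suppose instead that $Q$ contains all five hubs. In a regular block, a hub $u\notin S$ receives only blue slots. By (c) and (b), each of them has type $S$, so there is at most one. By (a), therefore, every hub belongs to some $S$. If all degrees in $\Gamma$ were at most two, then $\Gamma$ would be a $5$-cycle by (d), contradicting (b). So some $p$ has degree at least three, and by (b) it belongs to every $S$. Thus $\{p,u\}$ meets all edges for every $u\ne p$, and so $p$ alone meets all edges.

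\emph{Third, at most $20$ regular blocks have $p\notin S$}, where $p$ is the center of the star. Let their number be $\beta>0$. Such a block has $S\supseteq Q\setminus\{p\}$ by (b), so $|Q|=3$ and $S\subseteq Q$. The two hubs outside $Q$ receive nothing from such a block. They receive at most four slots from any other regular block, since there $p\in S$. Hence $400\le4(100-\beta)+80$, that is, $\beta\le20$.

So at least $72$ regular blocks have $S=\{p,u\}$ for some $u$. In such a block, choose $q\in Q\setminus S$, and consider the three slots whose types contain $q$ but not $u$. The slot of type $\{p,q\}$ is red, so it goes to $p$. The other two have types disjoint from $S$, so they are blue. By (c) they go to $p$, the only neighbor of $q$. Thus $p$ receives at least $3\cdot72>200$ slots, a contradiction.
\end{proof}

\subsection{The Exchange}

Let $L=5^{1000}$, which bounds the number of assignments. Take $t$ from the product Ramsey theorem for $r=1000$, $\kappa=5^{5000^3}$, and this $L$. Put $T=21\cdot10^6\,t$.

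The \emph{main rule} has shape $(5,T)$ and is defined as follows. Write $A=\{v_1<\dots<v_5\}$. Cut $B$, in increasing order, into parts $B_1,\dots,B_{1000}$ of size $21000\,t$. For $u\in B_i$, the pair $uv_p$ is red if $p\in\tau(i)$ and blue otherwise.

\begin{lemma}\label{lem:trade}
Let $y$ be $k_1$-colorable and $z$ be $k_2$-colorable. Suppose that for some $(A,B)$, all red pairs of the main rule are edges of $y$ and all blue pairs are edges of $z$. Then there are a $k_1$-colorable $y'$ and a $k_2$-colorable $z'$ such that
\[y'+z'=y+z\qquad\text{and}\qquad\Phi(y')<\Phi(y)\,.\]
Moreover, $y'-y$ is $0$ or $-1$ on red pairs, $0$ or $1$ on blue pairs, and $0$ elsewhere.
\end{lemma}

\begin{proof}
\emph{Step 1: distinct classes.} Fix colorings of $y$ and $z$, and regard all their $k_1+k_2$ classes as distinct objects. For each pair $e$ between $A$ and $B$, choose a class $C(e)$ containing it. Take this class from $y$ if $e$ is red and from $z$ if $e$ is blue.

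Classes are matchings. So the five pairs at a vertex $u\in B$ get different classes, and each class is chosen at most five times. Hence $u$ shares a chosen class with at most $20$ other vertices of $B$. We can therefore greedily shrink every $B_i$ to size $t$ so that all remaining pairs have different classes $C(e)$.

\emph{Step 2: predictable rewirings.} A \emph{query} consists of distinct slots $i_1,i_2,i_3$ and distinct hubs $p_1,p_2,p_3$ such that $p_r\in\tau(i_r)$ holds either for all $r$ or for none. Given a query and vertices $u_r\in B_{i_r}$, the three classes $C(u_rv_{p_r})$ all come from $y$ or all come from $z$. Apply Lemma~\ref{lem:three}, with $k=3$, to their sum and the edges $u_rv_{p_r}$. Fix one resulting permutation and call it the \emph{answer}.

Each element of $B_1\times\dots\times B_{1000}$ determines a list of answers to all queries. There are at most $5000^3$ queries, and so at most $\kappa$ possible lists. By the product Ramsey theorem, we may shrink every $B_i$ to size $L$ so that each answer depends on the query alone.

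\emph{Step 3: a cycle.} For each assignment $f$, fix a red or blue triple by Lemma~\ref{lem:triple}. This triple and its hubs $p_r=f(i_r)$ form a query, with some answer $\pi$. Sending each $i_r$ to $p_{\pi(r)}$ gives another assignment. Call this transition a red or blue \emph{move}, according to the triple.

Repeating moves leads into a cycle of at most $L$ moves. Consider only the moves of this cycle from now on. At least one of them is red, since every blue move increases the number of red slots.

\emph{Step 4: placing the moves.} Fix a slot $i$. Each move whose triple contains $i$ gives an arc from the old hub of $i$ to its new hub, possibly a loop. These arcs form a closed walk of length at most $L$. Decompose the walk into simple directed cycles, and give each of them its own vertex of $B_i$.

Each move now has three arcs $p_r\to p_{\pi(r)}$, and these have vertices $u_r\in B_{i_r}$. We perform the move by replacing the edges $u_rv_{p_r}$ with $u_rv_{p_{\pi(r)}}$. This is done in $y$ for a red move and in $z$ for a blue move. Let $y'$ and $z'$ be the results of performing all the moves.

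A vertex $u$ carries at most one simple cycle. If hub $p$ lies on that cycle, the pair $uv_p$ is removed exactly once and inserted exactly once. Otherwise it is untouched. Hence $y'+z'=y+z$. Red pairs are removed only from $y$ and blue pairs only from $z$, which gives the stated values of $y'-y$.

Since no pair is removed twice, Step~1 shows that different moves use disjoint triples of classes. By Step~2, the sum of each such triple is still $3$-colorable after its move. So $y'$ is $k_1$-colorable and $z'$ is $k_2$-colorable.

Finally, a red move has $u_1<u_2<u_3$ and $v_{p_1}<v_{p_2}<v_{p_3}$. By the rearrangement inequality, it strictly decreases $\Phi(y)$. Blue moves do not change $y$, and there is at least one red move. Hence $\Phi(y')<\Phi(y)$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $y$ be $k_1$-colorable and $z$ be $k_2$-colorable, and let $0\le l\le y\le h\le y+z$. Then some $y^*\in[l,h]$ is reduced for the main rule and $k_1$-colorable, with $y+z-y^*$ being $k_2$-colorable.
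\end{lemma}

\begin{proof}
Among the vectors of $[l,h]$ with the two colorability properties, let $y^*$ minimize $\Phi$. Suppose that $(A,B)$ shows that $y^*$ is not reduced. Its red pairs satisfy $y^*_e>l_e\ge0$, so they are edges of $y^*$. Its blue pairs satisfy $y^*_e<h_e\le y_e+z_e$, so they are edges of $y+z-y^*$. Lemma~\ref{lem:trade} then gives a vector with the same two properties and smaller potential. This vector is still in the box, a contradiction.
\end{proof}

\section{Coloring in Time with a Subquadratic Exponent}

We now prove the two theorems. When the multiplicities are small, we halve the palette recursively and try only reduced vectors for the first half. When they are large, the recursion is too deep for this, so we use dynamic programming. There we must show that different branches keep arriving at the same few subproblems.

\mainthm*

\begin{proof}
We use the main rule throughout, so $D=O(n^{9/5})$. For $W\le n^{O(1)}$, Lemma~\ref{lem:count} gives $N(W)=2^{O(D\log n)}$.

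\medskip\noindent\emph{Small multiplicities.} Let all multiplicities be at most $W\le n^{O(1)}$. Then $\chi'\le dW$, so it suffices to test $k$-colorability for each $k\le dW$. For $k\le1$ the test is trivial. For $k\ge2$, apply Lemma~\ref{lem:split} to the box $[0,x]$. It shows that $x$ is $k$-colorable if and only if some reduced $y\in[0,x]$ is $\lceil k/2\rceil$-colorable with $x-y$ being $\lfloor k/2\rfloor$-colorable.

List all reduced $y$ and recurse on $y$ and $x-y$. Each call makes at most $2N(W)$ further calls, and the depth is $O(\log n)$. So we obtain $\chi'$ and an optimal coloring in time $2^{O(D\log^2n)}$ and polynomial space.

\medskip\noindent\emph{Arbitrary multiplicities.} Let $w$ be the input. Put
\[R=2d+\lceil2(d+1)\log(4d+4)\rceil\,,\qquad N=N(R)\,,\]
and define, with subscripts now denoting levels,
\[w_i=\lfloor w/2^i\rfloor\,,\qquad l_i=\max(w_i-R,0)\,,\qquad h_i(x)=\min\bigl(\lfloor x/2\rfloor,\ \max(w_i-1,0)\bigr)\,.\]
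The only \emph{state} of level $0$ is $w$. The \emph{children} of a state $x$ of level $i-1$ are the reduced vectors of the box $[l_i,h_i(x)]$. The states of level $i$ are all these children.

Every state of level $i$ lies in $[l_i,w_i]$. Hence after $O(s)$ levels the only state is $0$. In each coordinate and for each integer $\delta\ge0$,
\begin{equation}\label{eq:half}
x\ge w_{i-1}-\delta\quad\Longrightarrow\quad\lfloor x/2\rfloor\ge w_i-\lceil\delta/2\rceil\,.
\end{equation}
Taking $\delta=R$ shows that $l_i\le h_i(x)$, and that every pair where $w_i\ge R$ is free. The box has width at most $R$, so a state has at most $N$ children.

\medskip\noindent\textbf{Claim 1.} \emph{For a state $x$ of level $i-1$,}
\begin{equation}\label{eq:rec}
\chi'(x)=\min_{y,y'}\ \bigl(\chi'(y)+\chi'(y')+\chi'(x-y-y')\bigr)\,,
\end{equation}
\emph{where $y$ and $y'$ range over the children of $x$. Moreover, $0\le x-y-y'\le2R+1$ for all such $y,y'$.}

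\smallskip
The last assertion follows from $w_i-R\le y,y'\le\lfloor x/2\rfloor$ and $x\le2w_i+1$. The inequality ``$\le$'' in~\eqref{eq:rec} holds because $\chi'$ is subadditive.

For the converse, let $k=\chi'(x)$. Apply the Eisenbrand--Shmonin bound to the vectors $(M,1)$, where $M$ is a matching. It gives $x=\sum_j\alpha_jM_j$ with $\sum_j\alpha_j=k$ and at most $R-2d$ terms. Take $\lfloor\alpha_j/2\rfloor$ copies of each $M_j$. Their sum $y$ satisfies
\[x/2-(R-2d)/2\le y\le\lfloor x/2\rfloor\le w_i\,.\]
While $y=w_i>0$ holds at some pair, discard one of the taken matchings containing that pair. This happens at most $d$ times. Afterwards $y\le h_i(x)$ and $y\ge(x-R)/2\ge w_i-R$. So $y$ lies in $[l_i,h_i(x)]$.

Let $k_1$ matchings remain. The coloring of $x$ contains two disjoint copies of this collection. Therefore $x=y+y'+z$, where $y'=y$ is $k_1$-colorable and $z$ is $(k-2k_1)$-colorable. Since $h_i(x)\le\lfloor x/2\rfloor\le x-y'=y+z$, Lemma~\ref{lem:split} applies to $y$ and $z$. It replaces $y$ by a child of $x$ and changes $z$ accordingly. The new $y$ is still at most $\lfloor x/2\rfloor$, so the lemma also applies to $y'$ and the new $z$. Now $y$ and $y'$ are both children, and the three parts still need at most $k$ classes in total. This proves Claim~1.

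\medskip\noindent\textbf{Claim 2.} \emph{Every level has at most $N^{2\lambda}$ states, where $\lambda=\lceil\log R\rceil$.}

\smallskip
This is clear for levels $i\le2\lambda$. Let $i>2\lambda$, put $j=i-\lambda$, and let $F$ be the set of pairs where $w_i\ge1$. States of level $i$ vanish outside $F$. On $F$ we have $w_r\ge R$ for all $r\le j$.

Consider a chain of states $x_0=w,x_1,\dots,x_i$, each a child of the previous one. For each of the $\lambda$ levels $r=j-\lambda+1,\dots,j$, the vector $x_r|_F$ is reduced in the box $[l_r|_F,\,h_r(x_{r-1})|_F]$. Whatever the chain is, the set of free pairs of this box is exactly $F$. By Lemma~\ref{lem:count}, there are at most $N^\lambda$ possibilities for the sequence of these $\lambda$ codes.

We show that this sequence determines $x_j|_F$. Fix a pair $e\in F$ and consider only this coordinate. Suppose that some code has a number at $e$, and take the last one that does. It gives the value at its level. Each later value up to level $j$ is then given by $x_r=h_r(x_{r-1})$, since $h_r$ acts coordinatewise.

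Suppose instead that all $\lambda$ codes have $\top$ at $e$. Put $\delta_r=w_r-x_r$. Then $\delta_{j-\lambda}\le R$, and by~\eqref{eq:half} and the definition of $h_r$,
\[1\le\delta_r\le\max\bigl(1,\lceil\delta_{r-1}/2\rceil\bigr)\qquad\text{for }j-\lambda<r\le j\,.\]
As $2^\lambda\ge R$, we get $\delta_j=1$. So the value at $e$ is determined in this case too.

Thus $x_j|_F$ takes at most $N^\lambda$ values. For $j<r\le i$, the vector $x_r|_F$ is reduced in a box that depends only on $x_{r-1}|_F$. Each of these $\lambda$ further levels multiplies the count by at most $N$. Since $x_i=x_i|_F$, Claim~2 follows.

\medskip
The algorithm generates the states level by level, removing duplicates. It then evaluates~\eqref{eq:rec} from the last level back to level $0$. The terms $\chi'(x-y-y')$ are computed by the algorithm for small multiplicities. There are $O(s)$ levels, $N^{2\lambda}=2^{O(D\log^2n)}$ states per level, and at most $N^2$ choices of $(y,y')$ per state. The total time is $2^{O(D\log^2n)}\poly(s)$. With each state we can also store an optimal coloring within this bound, because there are only $2^{O(n\log n)}$ different matchings.
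\end{proof}

\optthm*

\begin{proof}
Order integer vectors by weight, and break ties lexicographically. This total order is preserved when the same vector is added to both sides. Define a rule of shape $(3,3)$ as follows: of the six perfect matchings between $A$ and $B$, the least one is red, and the other six pairs are blue.

Let $x$ be the greatest $k$-colorable vector of $[l,h]$. We claim that $x$ is reduced for this rule. Suppose that $(A,B)$ is a witness to the contrary, with red matching $M$. Then $M$ consists of edges of $x$. By Lemma~\ref{lem:three}, the vector $x-M+M'$ is $k$-colorable for some other perfect matching $M'$ between $A$ and $B$. It is obtained from $x$ by lowering some red pairs and raising some blue pairs by one, so it lies in the box. It is greater than $x$ because $M'$ is greater than $M$. This is a contradiction.

Since $\ex(n,K_{3,3})=O(n^{5/3})$, Lemma~\ref{lem:count} lists all reduced vectors of the box in time $(nk)^{O(n^{5/3})}\poly(s)$. Test each of them by Theorem~\ref{thm:main}, and return the greatest $k$-colorable one.
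\end{proof}

\end{document}
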